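\documentclass[11pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,enumerate}
\usepackage[hmargin=1.0in,vmargin=1.0in]{geometry}

\newcommand{\myparagraph}[1]{\smallskip\noindent\textbf{#1}}
\newcommand{\R}{\mathbb R}
\newcommand{\opt}{\mathsf{Opt}}
\newcommand{\blp}{\mathrm{BLP}}
\newcommand{\mc}{\mathrm{mc}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ex}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\argmin}{argmin}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}

\title{The Complexity of Continuous Valued CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A \emph{continuous valued constraint language} is a set of continuous real cost
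functions on a compact metric space. Its \emph{valued constraint satisfaction
problem} (VCSP) asks for the minimum of a weighted sum of these functions,
applied to any number of variables. Finite-valued CSPs on finite domains are of
this form, as are many convex and non-convex problems of continuous
optimisation.

We prove a dichotomy for \emph{all} such languages. Either the \emph{basic
linear programming relaxation} is exact, the language is equivalent to a convex
one, and the problem has an additive approximation scheme; or it is NP-hard to
approximate the optimum within some fixed fraction of the total weight. The
first case holds precisely when the language has a binary symmetric fractional
polymorphism. Unless P${}={}$NP, convexity, possibly hidden, is therefore the only
source of tractability. It follows that: (1) with \emph{arbitrary unary costs},
only submodular languages are tractable; (2) with \emph{signed weights}, only
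separable languages are tractable; (3) under a \emph{transitive compact symmetry
group}, only trivial languages are tractable; (4) minimising sums of distances on
a manifold is hard wherever there is \emph{positive curvature}.
\end{abstract}

\maketitle

\section{Introduction}

An instance of the valued constraint satisfaction problem (VCSP) is a sum of cost
functions, each depending on a few of the variables, and the task is to minimise
it. Restricting the cost functions to a fixed \emph{language}~\cite{CCJK06} gives
one problem for every language, and one would like to know which of these
problems are tractable. On finite domains the answer is known. Thapper and
\v{Z}ivn\'y~\cite{TZ12} showed that the basic linear programming relaxation (BLP)
solves a language exactly when the language has symmetric fractional
polymorphisms of all arities. For finite-valued languages arity two
suffices~\cite{KTZ15}, and every finite-valued language that BLP does not solve
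is NP-hard~\cite{TZ16}. Languages with infinite costs have been classified as
well~\cite{KKR17,Bul17,Zhuk20}.

In many applications the variables are not discrete. They are intensities,
positions, rotations, spins or quantum states, and the costs depend continuously
on them. Problems of this kind can be solved when they are convex, geodesically
convex~\cite{Bacak14} or submodular~\cite{Bach19}, and sometimes a change of
variables or a relaxation reveals convexity that was not apparent. Hardness has
been proved one problem at a time. This leaves a basic question: is there a
tractable continuous language that is not a convex one in disguise?

The finite-domain dichotomy does not answer it, because discretisation does not
preserve complexity. The function $(x+y)^2$ is convex on $[-1,1]$, but its
restriction to any finite symmetric grid that avoids $0$ is an NP-hard language.
The finite-domain proof does not carry over either. It relies on two-element sets
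of minimisers, and a convex language has none.

\myparagraph{Contribution}
We classify all languages of continuous cost functions on all compact metric
spaces. No smoothness, definability or bound on the dimension is assumed. Our main
result (Theorem~\ref{thm:main}) shows that such a language is either solved exactly
by BLP or can simulate Max-Cut to any accuracy. The first alternative is
equivalent to having a binary symmetric fractional polymorphism, which is a
randomised midpoint operation. It is also equivalent to having the same optimum,
on every instance, as a language of convex functions on a convex set.

This gives a complexity dichotomy (Theorem~\ref{thm:dich}). In the first case the
optimum can be approximated in polynomial time within any fixed fraction of the
total weight. In the second case this is NP-hard for some fraction. The hardness
rests only on the inapproximability of Max-Cut and uses no unproved conjecture. In
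particular, unless P${}={}$NP, no polynomial-time semidefinite relaxation is exact
on a language on which BLP is not. For finite domains we recover the finite-valued
results of~\cite{TZ12,KTZ15,TZ16}, which our proof does not use.

The main technical step is to extract Max-Cut from an arbitrary integrality gap.
A gap gives an instance with a finite symmetry group and no symmetric optimum. We
break ties among the optima, in a symmetric way, until no further tie can be
broken. On the set that remains, the negative of every expressible function is
again expressible, and this yields a metric that can be both minimised and
maximised (Theorem~\ref{thm:metric}). We then break ties once more, among the pairs
at maximum distance, and show that the resulting metric is a mixture of cuts
(Theorem~\ref{thm:cuts}).

Section~\ref{sec:examples} derives explicit classifications for languages with
arbitrary unary costs, with signed weights, or with a transitive symmetry group.
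It also treats sums of distances on Riemannian manifolds.

\myparagraph{Related work}
Over arbitrary infinite domains there is no dichotomy, even for decision
problems~\cite{BG08}. Sufficient conditions for LP relaxations to solve
infinite-domain VCSPs were given in~\cite{BMV22,VZ21}, with applications to
piecewise linear languages. Expressibility over infinite domains was studied
in~\cite{SV23}. A separate line of work concerns countable domains with an
oligomorphic automorphism group~\cite{BSL24} and includes a dichotomy for temporal
VCSPs~\cite{BBS24}. We know of no earlier classification of general continuous
languages.

Under the unique games conjecture, a semidefinite relaxation gives the optimal
approximation for every finite-valued language on a finite domain~\cite{Rag08}.
That theorem can be applied to a discretisation, but it does not say for which
languages the relaxation is exact. Among particular continuous problems,
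minimising the energy over product states was classified for two-qubit
interactions in~\cite{KPTWY25}, and vector Max-Cut in each fixed dimension was
shown hard to approximate in~\cite{Pid25}. The finite-domain counterparts of two
of our applications are the classifications of conservative
languages~\cite{KZ13} and of minimum $0$-extension problems~\cite{Kar98,Hir16}.

Several of our tools have predecessors. The duality argument in
Appendix~\ref{app:farkas} is that of~\cite{TZ12}. Graph covers were used to
describe the basic relaxation in~\cite{Von13}. Enforcing optimality by large
weights and adding constants to a core are standard on finite
domains~\cite{FZ16,HKP14}, and our construction of a core resembles that
of~\cite{Bod07}. Exchanging values between optimal solutions is central
to~\cite{KTZ15,TZ16}. The rounding in Section~\ref{sec:approx} is the variable
folding of~\cite{RS09}. Theorem~\ref{thm:cuts} is related to the embedding of
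median spaces in $L^1$~\cite{CDH10}, but is proved directly.

\section{Preliminaries}\label{sec:prelim}

Throughout, $D$ is a non-empty compact metric space, and $D^n$ carries the maximum
metric. A \emph{signature} $\tau$ is a possibly infinite set of function symbols
$f$ with arities $ar(f)\ge1$. A \emph{valued $\tau$-structure} $A$, or
\emph{language}, on $D$ assigns to each $f\in\tau$ a \emph{continuous} function
$f^A:D^{ar(f)}\to\R$. A \emph{finite reduct} of $A$ keeps finitely many of the
symbols.

An \emph{instance} $I$ has a finite set $X$ of variables and finitely many
\emph{terms} $(w_j,f_j,\bar x_j)$. Here $w_j\ge0$ is rational, $f_j\in\tau$, and
$\bar x_j\in X^{ar(f_j)}$ may contain repetitions. The measure of an assignment
$s:X\to D$ is
\[
 I(s)=\sum_j w_j f_j^A(s(\bar x_j)).
\]
We write $\opt_A(I)$ for the minimum measure and $\|I\|=\sum_jw_j$ for the total
weight.

Two $\tau$-structures are \emph{equivalent} if they have the same optimum on every
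instance. A structure is \emph{convex} if its domain is a compact metrisable convex
subset of a locally convex space and its cost functions are convex. A function of
several arguments is \emph{separable} if it is a sum of functions of one argument
each.

\subsection{Fractional Polymorphisms}

An operation $g:D^m\to D$ is \emph{symmetric} if its value does not depend on the
order of its arguments. Operations need not be continuous. The set $\Omega_m$ of
symmetric $m$-ary operations is a compact Hausdorff space under pointwise
convergence.

\begin{definition}
An $m$-ary \emph{symmetric fractional polymorphism} of $A$ is a Radon probability
measure $\omega$ on $\Omega_m$ such that, for all $f\in\tau$ and
$\bar a_1,\dots,\bar a_m\in D^{ar(f)}$,
\begin{equation}\label{eq:fpol}
 \int f^A(g(\bar a_1,\dots,\bar a_m))\,d\omega(g)\ \le\ \frac1m\sum_{l=1}^m f^A(\bar a_l),
\end{equation}
where $g$ acts coordinate by coordinate.
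\end{definition}

The integrand is a continuous function of $g$, so the integral exists.

\subsection{Expressible Functions and Definable Sets}

Let $\ex A_n$ be the uniform closure of the set of functions
$\bar x\mapsto c+\min_{\bar y}I(\bar x,\bar y)$ on $D^n$, where $I$ is an instance
and $c\in\R$. Its members are continuous, and we call them \emph{expressible}.
Expressible functions are closed under sums, multiplication by non-negative reals,
and minimisation over variables. They are also closed under permuting variables,
identifying variables, and adding dummy variables.

\begin{definition}
A non-empty closed set $Y\subseteq D^n$ is \emph{definable} (in $A$) if for every
$\eps>0$ there is a non-negative $\varphi\in\ex A_n$ such that $\varphi\le\eps$ on
$Y$, and $\varphi(x)\ge1$ whenever $\dist(x,Y)\ge\eps$.
\end{definition}

By scaling, we can then find, for all $\eta,\beta,K>0$, a non-negative expressible
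$\varphi$ that is at most $\eta$ on $Y$ and at least $K$ at distance $\beta$ or
more from $Y$. For each definable $Y$ we fix a map $r_Y$ that sends every point to a
nearest point of $Y$. Variables can be confined to definable sets at an arbitrarily
small cost.

\begin{lemma}\label{lem:penalty}
Let $Y_i\subseteq D^{n_i}$ be definable for $1\le i\le k$, let $h$ be continuous on
$\prod_iD^{n_i}$, and let $\eta>0$. There are non-negative
$\varphi_i\in\ex A_{n_i}$ with $\varphi_i\le\eta$ on $Y_i$ such that, everywhere,
\[
 h(x_1,\dots,x_k)+\sum_i\varphi_i(x_i)\ \ge\ h(r_{Y_1}(x_1),\dots,r_{Y_k}(x_k))-\eta .
\]
If $Y_i=D^{n_i}$, then we can take $\varphi_i=0$.
\end{lemma}

\begin{proof}
Choose $\beta$ so that $h$ varies by at most $\eta$ over distances below $\beta$.
Let $\varphi_i$ be at least $2\max|h|$ at distance $\beta$ or more from $Y_i$.
\end{proof}

The following closure properties are proved in Appendix~\ref{app:closure}.

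\begin{lemma}\label{lem:closure}
\begin{enumerate}[(a)]
\item The set $D^n$ is definable, and so are products and coordinate projections of
definable sets.
\item If $Y$ is definable and $h$ is expressible, then $x\mapsto\min_{y\in Y}h(x,y)$
is expressible.
\item If $Y\subseteq D^n$ is definable and $u\in\ex A_n$, then $\argmin_Yu$ is
definable.
\item The intersection of a non-empty chain of definable sets is definable.
\end{enumerate}
\end{lemma}

The next lemma describes what is left when no more ties can be broken
symmetrically.

\begin{lemma}\label{lem:minimal}
Let a finite group $G$ act on $D^n$ by permuting coordinates. Every $G$-invariant
definable set contains a minimal $G$-invariant definable set $Y$. For every
$u\in\ex A_n$, the sum $\sum_{\kappa\in G}u(\kappa y)$ is constant on $Y$.
\end{lemma}

\begin{proof}
The set $Y$ exists by Lemma~\ref{lem:closure}(d) and Zorn's lemma. The sum is an
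invariant expressible function. Its minimisers in $Y$ form an invariant definable
set, which must be all of $Y$.
\end{proof}

When $G$ is trivial, we speak of a \emph{minimal definable set}. All expressible
functions are constant on such a set.

\subsection{The Structure $A_c$ with Constants}

A tuple is \emph{generic} if it belongs to a minimal definable set. We now find a
part of the domain that suffices for all minimisations and in which such tuples
are plentiful.

\begin{lemma}\label{lem:core}
There is a sequence $c_1,c_2,\dots$ in $D$, with closure $P$, such that:
\begin{enumerate}[(a)]
\item $(c_1,\dots,c_r)$ is generic for infinitely many $r$;
\item for every $h\in\ex A_{m+n}$ and $\bar p\in P^m$, where $m\ge0$, the minimum of
$h(\bar p,\cdot)$ over $D^n$ is attained in $P^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $D$ is compact metric, each $\ex A_k$ has a countable dense subset. A
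\emph{task} consists of integers $m\ge0$ and $n\ge1$, a function $h$ from the dense
subset of $\ex A_{m+n}$, and indices $i_1,\dots,i_m$. List the tasks so that each
occurs infinitely often.

We build the sequence in blocks, starting from the empty tuple. Suppose that
$\bar c=(c_1,\dots,c_r)$ lies in a minimal definable set $T$. If the next task has
an index larger than $r$, skip it. Otherwise consider the minimisers of
$(\bar t,\bar a)\mapsto h(t_{i_1},\dots,t_{i_m},\bar a)$ in $T\times D^n$. They form
a definable set, which contains a minimal definable set $T'$. The projection of $T'$
to $D^r$ is a definable subset of $T$, so it equals $T$. Hence
$(\bar c,\bar a)\in T'$ for some $\bar a$, which we append to the sequence. The
longer tuple is generic, and $\bar a$ minimises $h(c_{i_1},\dots,c_{i_m},\cdot)$.

This gives (a). The minima of $h(\bar p,\cdot)$ over $D^n$ and over $P^n$ depend
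continuously on $(h,\bar p)$, and they agree on a dense set of such pairs. This
gives (b).
\end{proof}

Fix such a sequence. Let $A_c$ be the structure on $P$ whose cost functions are the
restrictions to $P^n$ of all functions $h(\bar p,\cdot)$ with $h\in\ex A_{m+n}$ and
$\bar p\in P^m$. By Lemma~\ref{lem:core}(b), this family is closed under
minimisation over $P$, as well as under the other operations that build instances.
Thus $\ex{A_c}_n$ is just its uniform closure, and we have the following facts.
\begin{enumerate}[(C1)]
\item Every instance of VCSP$(A)$ has the same optimum over $P$ as over $D$.
\item Substituting elements of $P$ for some arguments of a function expressible in
$A_c$ gives a function expressible in $A_c$.
\item Every function expressible in $A_c$ is a uniform limit of restrictions of
functions $h(\bar c,\cdot)$, where $h$ is expressible in $A$ and $\bar c$ is a
generic initial segment of the sequence.
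\end{enumerate}

\subsection{Simulating Max-Cut}

A graph $H=(V,E)$ may have loops and parallel edges, and its edges carry an
arbitrary orientation. We write $\mc(H)$ for the size of a maximum (undirected) cut.

\begin{definition}\label{def:sim}
The structure $A$ \emph{simulates Max-Cut} if for every $\eta>0$ there are $r\ge0$,
$n\ge1$ and $\psi\in\ex A_{r+2n}$ such that, for every graph $H=(V,E)$,
\[
 \Big|\ \mc(H)+\min_{t\in D^r,\ x\in(D^n)^V}\ \sum_{uv\in E}\psi(t,x_u,x_v)\ \Big|\ \le\ \eta|E| .
\]
\end{definition}

The variables $t$ are shared by all edges. They allow us to remove constants.

\begin{lemma}\label{lem:transfer}
If $A_c$ simulates Max-Cut with $r=0$, then $A$ simulates Max-Cut.
\end{lemma}

\begin{proof}
Let $\psi\in\ex{A_c}_{2n}$ have error $\eta$. By (C3) it is within $\eta$ of some
$h(\bar c,\cdot,\cdot)$ on $P^{2n}$, where $\bar c$ lies in a minimal definable set
$T$ of $A$. For a graph $H$, put
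\[
 m_H(t)=\min_{x\in(D^n)^V}\sum_{uv\in E}h(t,x_u,x_v).
\]
By Lemma~\ref{lem:core}(b), $|m_H(\bar c)+\mc(H)|\le2\eta|E|$. The function $m_H$ is
expressible in $A$, so it is constant on $T$. Lemma~\ref{lem:penalty} gives a
function $\varphi$, independent of $H$, with $0\le\varphi\le\eta$ on $T$ and
$h(t,x,x')+\varphi(t)\ge h(r_T(t),x,x')-\eta$ everywhere. Hence $h+\varphi$ satisfies
Definition~\ref{def:sim} with error $3\eta$.
\end{proof}

\section{Basic Linear Programming Relaxation}\label{sec:blp}

The unknowns of the \emph{basic LP relaxation} of an instance $I$ are Borel
probability measures: one measure $\mu_x$ on $D$ for each variable $x$, and one
measure $\lambda_j$ on $D^{ar(f_j)}$ for each term.
\begin{equation}\label{eq:blp}
\begin{array}{ll}
 \inf & \displaystyle\sum_j w_j\int f_j^A\,d\lambda_j\\[2ex]
 \text{s.t.} & \text{the $i$th marginal of $\lambda_j$ is $\mu_{\bar x_j[i]}$, for all $j$ and $i$.}
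\end{array}
\end{equation}
We denote its value by $\blp(I,A)$. Point masses show that
$\blp(I,A)\le\opt_A(I)$. On a finite domain this is the usual relaxation, in the
form that does not tie repeated variables within a term together.

Given finitely many cost functions and $\eps>0$, there are a finite set
$F\subseteq D$ and a Borel map $D\to F$ which, applied to all arguments, changes each
of these functions by at most $\eps$. We call such an $F$ an \emph{$\eps$-net} for
them. Pushing a feasible solution forward under this map keeps it feasible.
Restricting~\eqref{eq:blp} to measures on $F$ therefore gives a finite linear program
whose value is between $\blp(I,A)$ and $\blp(I,A)+\eps\|I\|$.

Let $G$ be a finite group. A \emph{$G$-lift} $\tilde I$ of $I$ is specified by an
element $\pi_{j,i}\in G$ for each position $i$ of each term $j$. Its variable set is
$X\times G$, and its measure is
\[
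 \tilde I(s)=\sum_j\sum_{\rho\in G}w_j\,
 f_j^A\big(s(\bar x_j[1],\rho\pi_{j,1}),\dots,s(\bar x_j[k_j],\rho\pi_{j,k_j})\big),
 \qquad k_j=ar(f_j).
\]
The group acts on assignments by $(\kappa s)(x,\rho)=s(x,\kappa^{-1}\rho)$, and this
action preserves the measure. If $s(x,\rho)$ does not depend on $\rho$, then
$\tilde I(s)\ge|G|\,\opt_A(I)$.

\begin{lemma}\label{lem:lift}
If $\blp(I,A)<\opt_A(I)$, then $\opt_A(\tilde I)<|G|\,\opt_A(I)$ for some finite
group $G$ and some $G$-lift $\tilde I$ of $I$.
\end{lemma}

\begin{proof}
Over a fine enough net, the finite linear program has value below $\opt_A(I)$. Its
constraints are rational, so it has a rational optimal solution $(\lambda,\mu)$. Let
$M$ be a common denominator. Write $\mu_x$ as the uniform distribution on a list
$a_x(1),\dots,a_x(M)$, and $\lambda_j$ as the uniform distribution on a list of
tuples $\bar b_{j,1},\dots,\bar b_{j,M}$. By the marginal constraints there are
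permutations $\pi_{j,i}$ of $\{1,\dots,M\}$ such that
\[
 \bar b_{j,l}[i]=a_{\bar x_j[i]}(\pi_{j,i}^{-1}(l))\qquad\text{for all $l$.}
\]
These permutations specify a lift with $G=S_M$. The assignment
$s(x,\rho)=a_x(\rho^{-1}(1))$ gives the term $(j,\rho)$ the tuple
$\bar b_{j,\rho^{-1}(1)}$. Its measure is thus $|G|$ times the value of
$(\lambda,\mu)$.
\end{proof}

\section{Characterisation}\label{sec:char}

\begin{definition}
BLP \emph{solves} VCSP$(A)$ if no instance $I$ has $\blp(I,A)<\opt_A(I)$.
\end{definition}

\begin{theorem}[Main]\label{thm:main}
Let $A$ be a valued structure with continuous cost functions on a compact metric
space. The following are equivalent.
\begin{enumerate}[(i)]
\item BLP solves VCSP$(A)$.
\item $A$ is equivalent to a convex structure.
\item $A$ has symmetric fractional polymorphisms of all arities.
\item $A$ has a binary symmetric fractional polymorphism.
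\item $A$ does not simulate Max-Cut.
\end{enumerate}
\end{theorem}

The substance of the theorem is $\text{(v)}\Rightarrow\text{(i)}$, which we prove
first. Until that is done, ``definable'' and ``expressible'' refer to $A_c$.

Let $Y\subseteq P^n$ be definable. A function on $Y^k$ is \emph{expressible on $Y$}
if it is the restriction of a member of $\ex{A_c}_{kn}$. Such functions are closed
under non-negative linear combinations, under minimisation over $Y$
(Lemma~\ref{lem:closure}(b)), and under substitution of points of $Y$ (by (C2)).

Suppose that $Y$ is minimal among the $G$-invariant definable sets. Then
Lemma~\ref{lem:minimal} and (C2) give the following property of every $h$ that is
expressible on $Y$, for each argument position $i$:
\begin{equation}\label{eq:flat}
 \sum_{\kappa\in G}h(y_1,\dots,\kappa y_i,\dots,y_k)\quad\text{does not depend on $y_i\in Y$.}
\end{equation}

\begin{theorem}\label{thm:metric}
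Assume that BLP does not solve VCSP$(A)$. Then there are a definable set $Y$ and a
non-zero pseudometric $d$ on $Y$ such that both $d$ and $-d$ are expressible on $Y$.
\end{theorem}

\begin{proof}
Take $I$, $G$ and $\tilde I$ from Lemma~\ref{lem:lift}, and put
$v=\opt_A(\tilde I)$, so that $v<|G|\,\opt_A(I)$. By (C1) and
Lemma~\ref{lem:closure}(c), the assignments in $P^{X\times G}$ of measure $v$ form a
$G$-invariant definable set. Let $Y$ be a minimal $G$-invariant definable subset of
it.

\medskip
\noindent\emph{Negation.}
Let $h$ be a $k$-ary function expressible on $Y$. Applying~\eqref{eq:flat} to each
argument in turn shows that
\[
 \sum_{(\kappa_1,\dots,\kappa_k)\in G^k}h(\kappa_1y_1,\dots,\kappa_ky_k)
\]
is constant on $Y^k$. One summand is $h$ itself, and all summands are expressible on
$Y$. Up to a constant, $-h$ is the sum of the other summands. So $-h$ is expressible
on $Y$.

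\medskip
\noindent\emph{Interaction.}
For a family $(s_\rho)_{\rho\in G}$ of members of $Y$, let $h((s_\rho)_\rho)$ be the
measure in $\tilde I$ of the mixed assignment $(x,\rho)\mapsto s_\rho(x,\rho)$. This
function is expressible on $Y$. It is at least $v$ everywhere, and it equals $v$ when
all its arguments coincide.

Suppose that $h$ is separable on $Y^G$. Regrouping its one-argument summands gives
\[
 \sum_{\kappa\in G}h\big((s_{\kappa\rho})_\rho\big)=\sum_{\kappa\in G}h(s_\kappa,\dots,s_\kappa)=|G|\,v .
\]
Every term on the left is at least $v$, so $h=v$ on all of $Y^G$. Now fix $s\in Y$
and take $s_\rho=\rho s$. The mixed assignment is $(x,\rho)\mapsto s(x,\mathrm{id})$.
It does not depend on $\rho$, so its measure is at least $|G|\,\opt_A(I)>v$. This is
a contradiction.

Thus $h$ is not separable. So the effect on $h$ of changing some argument depends on
the other arguments. By changing those one at a time, we find a single one on which
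it depends. Fixing all the remaining arguments gives a binary function $h_0$,
expressible on $Y$, for which
\[
 q(y,y',z,z')=h_0(y,z)-h_0(y',z)-h_0(y,z')+h_0(y',z')
\]
is not identically zero on $Y^4$.

\medskip
\noindent\emph{The metric.}
Put $d(y,y')=\max_{z,z'\in Y}q(y,y',z,z')$. This is the oscillation of
$h_0(y,\cdot)-h_0(y',\cdot)$ on $Y$, so it is a non-zero pseudometric. By the first
step $-q$ is expressible on $Y$. Hence so is $-d=\min_{z,z'}(-q)$, and by the first
step again so is $d$.
\end{proof}

\begin{theorem}\label{thm:cuts}
Let $Y$ and $d$ be as in the conclusion of Theorem~\ref{thm:metric}. Then there are a
definable set $Z$ and a function $\delta$ on $Z^2$ such that $-\delta$ is expressible
on $Z$ and, for every graph $H=(V,E)$,
\[
 \max_{x\in Z^V}\sum_{uv\in E}\delta(x_u,x_v)=\mc(H).
\]
\end{theorem}

\begin{proof}
Scale $d$ so that its maximum is $1$. The pairs $(y,y')\in Y\times Y$ with
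$d(y,y')=1$ are the minimisers of $-d$, so they form a definable set. This set is
invariant under the swap $\sigma(y,y')=(y',y)$. Let $Z$ be a minimal
$\sigma$-invariant definable subset of it. For $x,x'\in Z$, let $\delta(x,x')$ be the
$d$-distance between the first components of $x$ and $x'$. Then $\delta$ is a
pseudometric on $Z$, both $\delta$ and $-\delta$ are expressible on $Z$, and
$\delta(x,\sigma x)=1$.

By~\eqref{eq:flat}, the sum $\delta(x,x')+\delta(\sigma x,x')$ does not depend on
$x$. Evaluating it at $x=x'$ gives
\begin{equation}\label{eq:antipodal}
 \delta(\sigma x,x')=1-\delta(x,x'),\qquad\text{and hence}\qquad
 \delta(\sigma x,\sigma x')=\delta(x,x').
\end{equation}

Placing the two sides of a maximum cut at points $a$ and $\sigma a$ shows that the
maximum in the theorem is at least $\mc(H)$. For the other inequality, fix
$x_1,\dots,x_N\in Z$. It suffices to find a random vector $b\in\{0,1\}^N$ with
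\begin{equation}\label{eq:goal}
 \Pr[b_i\ne b_j]\ \ge\ \delta(x_i,x_j)\qquad\text{for all $i\ne j$.}
\end{equation}

\medskip
\noindent\emph{The agreement function.}
Put $e(x;y,z)=\delta(x,y)+\delta(y,z)-\delta(x,z)$, which is non-negative, and define
\[
 \Lambda(x_1,\dots,x_N)=\max_{y,z\in Z}\Big[\delta(y,z)-\sum_{i=1}^Ne(x_i;y,z)\Big].
\]
(In a Hamming cube of diameter $1$, this would be the fraction of coordinates on
which all $x_i$ agree.) We claim that, for all arguments in $Z$,
\begin{equation}\label{eq:Lambda}
 \Lambda(a,\dots,a)=1\qquad\text{and}\qquad
 0\le\Lambda(x_1,\dots,x_N)\le1-\delta(x_i,x_j)\quad\text{for $i\ne j$.}
\end{equation}
The bracket is at most $\delta(y,z)\le1$, and it is $0$ when $y=z$. If all $x_i$
equal $a$, then it is $1$ for $y=a$ and $z=\sigma a$. It remains to prove the last
inequality. By the triangle inequality and~\eqref{eq:antipodal},
\begin{align*}
 \delta(x_i,y)+\delta(x_j,y)&\ge\delta(x_i,x_j),\\
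 \delta(x_i,z)+\delta(x_j,z)&=2-\delta(x_i,\sigma z)-\delta(x_j,\sigma z)\le2-\delta(x_i,x_j).
\end{align*}
Therefore the bracket is at most
\[
 \delta(y,z)-e(x_i;y,z)-e(x_j;y,z)\ \le\ 2-2\delta(x_i,x_j)-\delta(y,z).
\]
Averaging this with the bound $\delta(y,z)$ proves~\eqref{eq:Lambda}. In particular,
$\Lambda$ vanishes whenever its arguments include both a point and its image under
$\sigma$.

\medskip
\noindent\emph{The random cut.}
For $b\in\{0,1\}^N$ define
\[
 p(b)=\tfrac12\,\Lambda(\sigma^{b_1}x_1,\dots,\sigma^{b_N}x_N)\ \ge\ 0 .
\]
The function $-\Lambda$ is a minimum over $Z$ of a sum of terms $\pm\delta$, so it is
expressible on $Z$. By~\eqref{eq:flat}, summing $p(b)$ over both values of $b_l$
gives a quantity that does not depend on $x_l$.

To compute $\sum_bp(b)$, we may therefore replace every $x_l$ by one point $a$. Only
the two constant vectors $b$ then contribute, each with $\frac12$. So $p$ is a
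probability distribution.

Similarly, to compute $\sum_{b:\,b_i=b_j}p(b)$ we may replace $x_l$ by $x_i$ for
every $l\notin\{i,j\}$. Again only the two constant vectors contribute.
By~\eqref{eq:antipodal} and~\eqref{eq:Lambda}, each contributes at most
$\frac12(1-\delta(x_i,x_j))$. This proves~\eqref{eq:goal}.
\end{proof}

We can now prove $\text{(v)}\Rightarrow\text{(i)}$. Suppose that (i) fails, and take
$Z$ and $\delta$ from Theorems~\ref{thm:metric} and~\ref{thm:cuts}. Let $h$ be an
expressible function that restricts to $-\delta$ on $Z^2$. Apply
Lemma~\ref{lem:penalty} in $A_c$ with $Y_1=Y_2=Z$, and put
$\psi(x,x')=h(x,x')+\varphi_1(x)+\varphi_2(x')$. Then $\psi\le-\delta+2\eta$ on
$Z^2$, and $\psi(x,x')\ge-\delta(r_Z(x),r_Z(x'))-\eta$ everywhere. So $A_c$ simulates
Max-Cut with $r=0$. By Lemma~\ref{lem:transfer}, (v) fails.

\medskip
The implication $\text{(i)}\Rightarrow\text{(iii)}$ is the following theorem. Its
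proof, by duality, is in Appendix~\ref{app:farkas}.

\begin{theorem}\label{thm:farkas}
If BLP solves VCSP$(A)$, then $A$ has symmetric fractional polymorphisms of all
arities.
\end{theorem}

Clearly $\text{(iii)}\Rightarrow\text{(iv)}$. For
$\text{(iv)}\Rightarrow\text{(v)}$, let $\omega$ be a binary symmetric fractional
polymorphism. Inequality~\eqref{eq:fpol} extends to all expressible functions: it is
preserved by non-negative combinations and by uniform limits, and it is preserved by
minimisation because $g$ can be applied to the minimising values too. Suppose that
$\psi$ satisfies Definition~\ref{def:sim} with $\eta<\frac12$. The graph with two
oppositely oriented parallel edges gives $t,x,x'$ with
\[
 \psi(t,x,x')+\psi(t,x',x)\le-2+2\eta .
\]
By~\eqref{eq:fpol} there is a symmetric $g$ with $\psi(g(t,t),y,y)\le-1+\eta$, where
$y=g(x,x')=g(x',x)$. The graph with a single loop shows that this value is at least
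$-\eta$, a contradiction.

It remains to prove $\text{(i)}\Leftrightarrow\text{(ii)}$. The Borel probability
measures on $D$, with the weak topology, form a compact metrisable convex set. Define
a structure $B$ on this set by
\[
 f^B(\mu_1,\dots,\mu_k)=\min\Big\{\int f^A\,d\lambda\ :\ \lambda\text{ has marginals }\mu_1,\dots,\mu_k\Big\}.
\]
Mixing the measures $\lambda$ shows that $f^B$ is convex. Two measures that are close
in the weak topology can be coupled so that their samples are close with high
probability. Gluing such couplings to $\lambda$ shows that $f^B$ is continuous. By
construction $\opt_B(I)=\blp(I,A)$, so (i) implies (ii).

Conversely, let $B$ be any convex structure and let $\tilde I$ be a $G$-lift of $I$.
Averaging an assignment of $\tilde I$ over $G$ and using convexity gives
$\opt_B(\tilde I)\ge|G|\,\opt_B(I)$. If $A$ is equivalent to $B$, then the same holds
for $A$, and (i) follows from Lemma~\ref{lem:lift}. This completes the proof of
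Theorem~\ref{thm:main}.

\section{Approximability}\label{sec:approx}

The optimum of a continuous instance need not have a finite description, so we
measure complexity through approximation.

\begin{definition}
A structure $A$ is \emph{tractable} if, for every finite reduct and every $\eps>0$,
some polynomial-time algorithm finds an assignment of measure at most
$\opt_A(I)+\eps\|I\|$, together with an estimate of $\opt_A(I)$ within $\eps\|I\|$.
It is \emph{hard} if, for some finite reduct and some $\eps>0$, estimating
$\opt_A(I)$ within $\eps\|I\|$ is NP-hard.
\end{definition}

For a fixed reduct and a fixed $\eps$, our algorithm uses a fixed finite subset of
$D$ and a fixed table of rational numbers. We therefore need no computability
assumption on $A$.

\begin{theorem}[Dichotomy]\label{thm:dich}
Let $A$ be a valued structure with continuous cost functions on a compact metric
space. If $A$ satisfies the conditions of Theorem~\ref{thm:main}, then it is
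tractable. Otherwise it is hard.
\end{theorem}

\begin{proof}
Assume that BLP solves VCSP$(A)$. Fix a finite reduct, with arities at most $k$ and
costs of absolute value at most $K$. Choose an $\eps$-net $F$ for it, and approximate
the costs on $F$ within $\eps$ by rationals. Solving~\eqref{eq:blp} over $F$ gives a
feasible solution $(\lambda,\mu)$ whose value is within $O(\eps)\|I\|$ of
$\opt_A(I)$. This is the required estimate.

To find an assignment, fix a positive integer $m\ge2kK|F|/\eps$. Replace each $\mu_x$
by a distribution $\mu'_x$ on $F$ whose probabilities are multiples of $1/m$, at total
variation distance at most $|F|/m$. Adjust each $\lambda_j$ to the new marginals, one
coordinate at a time. This alters a sample with probability at most $k|F|/m$, so the
value grows by at most $\eps\|I\|$.

Now identify all variables $x$ that have the same $\mu'_x$. The resulting instance
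$I'$ has at most $(m+1)^{|F|}$ variables, and the adjusted solution is feasible for
it. Hence
\[
 \opt_A(I')=\blp(I',A)\le\opt_A(I)+O(\eps)\|I\| .
\]
Try the constantly many assignments of $I'$ with values in $F$. The best one induces
an assignment of $I$ of measure at most $\opt_A(I)+O(\eps)\|I\|$. The implied
constants are absolute, so $A$ is tractable.

Assume next that $A$ simulates Max-Cut. There is a constant $\eta_0>0$ such that
estimating $\mc(H)$ within $\eta_0|E|$ is NP-hard~\cite{Has01}. Take $\psi$ from
Definition~\ref{def:sim} with $\eta=\eta_0/4$. Choose an instance $J$ and a rational
$c$ such that $c+\min_{\bar y}J(t,x,x',\bar y)$ is uniformly within $\eta$ of $\psi$.
Given $H$, let $I_H$ contain one copy of $J$ for each edge $uv$, on the variables
$t,x_u,x_v$ and fresh variables $\bar y$. Then $\|I_H\|=\|J\|\,|E|$ and
\[
 \big|\opt_A(I_H)+c|E|+\mc(H)\big|\le2\eta|E| .
\]
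If $\eps\|J\|\le2\eta$, an estimate of $\opt_A(I_H)$ within $\eps\|I_H\|$ gives an
estimate of $\mc(H)$ within $\eta_0|E|$. Only the finitely many symbols of $J$ are
used, so $A$ is hard.
\end{proof}

If $D=[0,1]^q$ and the cost functions are Lipschitz and computable in polynomial
time, then a grid serves as the net. In the tractable case the optimum is then
estimated in time polynomial in both the instance size and $1/\eps$. If $D$ is finite
and the costs are rational, then~\eqref{eq:blp} gives the optimum exactly.

\section{Tractable and Hard Valued Constraint Languages}\label{sec:examples}

By Theorem~\ref{thm:main}, one binary fractional polymorphism is enough to establish
tractability.

\begin{example}
For geodesically convex cost functions on a compact convex subset of a Hadamard
space, take the point mass at the midpoint operation. For cost functions that are
submodular with respect to some lattice order on $D$, give probability $\frac12$ each
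to the meet and the join. The lattice need not be distributive, and its operations
need not be continuous.
\end{example}

\begin{example}\label{ex:hemi}
Let $D$ be the hemisphere of unit vectors $(h,\sqrt{1-|h|^2})$ in $\R^q$, with the
costs $-x\cdot y$ and $-x\cdot a$ for $a\in D$. Let $g(x_1,x_2)$ be the point whose
$h$-part is the average of the $h$-parts of $x_1$ and $x_2$. The unit vector
$(x_1,x_2)/\sqrt2$ splits orthogonally into a copy of this average and a remainder.
The length of the remainder is the last coordinate of $g(x_1,x_2)$. Applying the
Cauchy--Schwarz inequality to the remainders gives
\[
 \tfrac12(x_1\cdot y_1+x_2\cdot y_2)\le g(x_1,x_2)\cdot g(y_1,y_2).
\]
Since also $g(a,a)=a$, the language is tractable.
\end{example}

In the other direction, condition (iv) is often easy to refute. We begin with
languages that allow arbitrary unary costs, as continuous Markov random fields with
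arbitrary data terms do.

\begin{corollary}\label{cor:conservative}
Let $A$ contain all continuous unary functions. If there is a linear order on $D$ for
which all cost functions are submodular, then $A$ is tractable. Otherwise it is hard.
\end{corollary}

\begin{proof}
We must construct the order from a binary symmetric fractional polymorphism $\omega$.
The unary costs show that $g(a,b)\in\{a,b\}$ almost surely, and that for $a\ne b$ each
value has probability $\frac12$.

Let $h$ be obtained from a cost function by fixing all but two arguments, taken in
either order. Suppose that
\begin{equation}\label{eq:strict}
 h(a,c)+h(b,d)<h(a,d)+h(b,c).
\end{equation}
The pair $(g(a,b),g(c,d))$ takes each of the values $(a,c)$ and $(b,d)$ with some
probability $p$, and each of the other two values with probability $\frac12-p$.
Inequality~\eqref{eq:fpol} forces $p=\frac12$.

Fix $g$ in the support of $\omega$, so that $g$ lies in every closed set of measure
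one. Then always $g(a,b)\in\{a,b\}$. Moreover, whenever~\eqref{eq:strict} holds,
$g(a,b)=a$ if and only if $g(c,d)=c$.

Call $u=h(\cdot,d)-h(\cdot,c)$ a \emph{probe} if $g(c,d)=c$. By the previous
paragraph, $u(a)<u(b)$ implies $g(a,b)=b$. So if $g(a,b)=a$, then $u(a)\ge u(b)$ for
every probe. Write $a\preceq b$ when $u(a)\ge u(b)$ for every probe. This preorder is
total, and we refine it to a linear order $<$.

Let $a<b$ and $c<d$. If $g(c,d)=c$, then $h(\cdot,d)-h(\cdot,c)$ is a probe, which
gives $h(a,c)+h(b,d)\le h(a,d)+h(b,c)$. If $g(c,d)=d$, then all probes agree on $c$
and $d$. One of the functions $\pm(h(b,\cdot)-h(a,\cdot))$ is a probe, so the same
inequality holds with equality. Thus every cost function is submodular in each pair of
arguments. On a product of chains this implies submodularity, by telescoping.
\end{proof}

\begin{corollary}\label{cor:signed}
Suppose that the negative of every cost function of $A$ is also a cost function. If
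all cost functions are separable, then $A$ is tractable. Otherwise it is hard.
\end{corollary}

\begin{proof}
For separable costs the objective of~\eqref{eq:blp} depends only on the measures
$\mu_x$, and linearly, so BLP is exact. Conversely, a binary symmetric fractional
polymorphism satisfies~\eqref{eq:fpol} with equality. Exchanging the $i$th entries of
$\bar a$ and $\bar b$ does not change $g(\bar a,\bar b)$, so it does not change
$f^A(\bar a)+f^A(\bar b)$. Fixing $\bar b$ and splitting off one argument at a time
shows that $f^A$ is separable.
\end{proof}

\begin{example}
Let $D$ be the set of density matrices on $\mathbb C^q$. A Hermitian operator $L$ on
$k$ sites gives the cost function
$\mathrm{tr}(L(\varrho_1\otimes\dots\otimes\varrho_k))$. This function is separable
exactly when $L$ is a sum of one-site operators. For any other fixed $L$, it is
therefore NP-hard to estimate the least energy of a product state, within some fixed
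fraction of the total weight, for signed sums of copies of $L$.

Each copy may be required to act on distinct sites. To see this, replace each variable
by $N$ sites, and each term by its average over all choices of distinct sites from the
corresponding groups. The energy of a product state is then within $O(\|I\|/N)$ of the
measure of the group averages. NP-hardness for $q=k=2$ was proved in~\cite{KPTWY25}.
\end{example}

\begin{corollary}\label{cor:transitive}
Suppose that a compact group acts continuously and transitively on $D$ and preserves
every cost function. If each cost function attains its minimum at a constant tuple,
then constant assignments are optimal for all instances. Otherwise $A$ is hard.
\end{corollary}

\begin{proof}
The first claim follows from transitivity. For the second, average a minimiser of
$f^A$ over the group. All marginals of the resulting measure equal the unique invariant
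probability measure on $D$. So the relaxation of the one-term instance $f(x,\dots,x)$
has value $\min f^A$, and it is exact only if some constant tuple is a minimiser.
\end{proof}

\begin{example}
The cost $x\cdot y$ on a sphere gives vector Max-Cut in a fixed dimension, which is
therefore hard; compare~\cite{Pid25}. On a compact group with a left-invariant metric,
the cost $\dist(x,y\gamma)$ is hard for every single element $\gamma\ne1$. This covers
synchronisation over every non-trivial compact metrisable group.
\end{example}

Our last application is the continuous form of the minimum $0$-extension problem.

\begin{corollary}\label{cor:curvature}
Let $D$ be a compact subset of a complete connected Riemannian manifold with distance
$d$. Let $A$ consist of $d(x,y)$ and the functions $d(x,a)$ for $a\in D$.
\begin{enumerate}[(a)]
\item If the manifold is simply connected with non-positive sectional curvature, and
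$D$ is convex, then $A$ is tractable.
\item If some sectional curvature is positive at an interior point of $D$, then $A$ is
hard.
\end{enumerate}
\end{corollary}

\begin{proof}
In case (a) the distance is geodesically convex~\cite{Bacak14}. For (b), suppose that
$\omega$ is a binary symmetric fractional polymorphism. The unary costs show that the
expected distances from $g(a,b)$ to $a$ and to $b$ are both at most $d(a,b)/2$. So if
$a$ and $b$ are joined by a unique shortest geodesic $\gamma:[0,1]\to D$, then almost
surely $g(a,b)=\gamma(\theta)$, where the random parameter $\theta$ has mean $\frac12$.

Take a tangent plane of positive curvature at an interior point, and a non-degenerate
triangle in it. Scale the triangle down and map its vertices to $D$ by the exponential
map. We obtain three points in a strongly convex neighbourhood that satisfy all
triangle inequalities strictly.

Let $\gamma$ be a side, of length $\ell$. Take a Jacobi field $J$ along $\gamma$ with
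$J'(0)=0$, where $J(0)$ is a unit normal that spans with $\gamma'(0)$ a plane close to
the chosen one. The Jacobi equation gives $|J'|=O(\ell^2)$ and
$|J|''\le-c\ell^2+O(\ell^4)$ for a constant $c>0$. So $|J|$ is strictly concave if the
triangle is small enough.

Let $\gamma_s$ be a variation through geodesics with field $J$. Since $J$ is normal,
the distance from $\gamma(\theta)$ to the curve $\gamma_s$ is $s|J(\theta)|+o(s)$,
uniformly in $\theta$. Apply~\eqref{eq:fpol} to $d$ and the pairs
$(\gamma(0),\gamma_s(0))$ and $(\gamma(1),\gamma_s(1))$, and let $s\downarrow0$. We get
\[
 \mathbb E\,|J(\theta)|\le\tfrac12\big(|J(0)|+|J(1)|\big).
\]
By strict concavity and $\mathbb E\,\theta=\frac12$, the parameter $\theta$ is $0$ or
$1$, each with probability $\frac12$.

Thus $g$ almost surely selects one endpoint of each side. Name the vertices $a,b,c$ in
any order, and let $p$ be the probability that $g(a,b)=g(a,c)=a$.
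Inequality~\eqref{eq:fpol} for the pairs $(a,a)$ and $(b,c)$ reads
\[
 p\,d(b,c)+(\tfrac12-p)\big(d(a,b)+d(a,c)\big)\le\tfrac12\,d(b,c).
\]
This forces $p=\frac12$. So almost surely each vertex is selected on both of its sides
or on neither. That is impossible, since the number of sides is odd.
\end{proof}

Example~\ref{ex:hemi} shows that the choice of cost matters here: squared Euclidean
distances on a hemisphere are tractable despite the positive curvature.

\section{Conclusions}

For continuous cost functions on a compact metric space, the basic linear programming
relaxation is exact unless the language simulates Max-Cut. If P${}\ne{}$NP, the
languages with an additive approximation scheme are therefore exactly those that are
equivalent to convex ones.

Compactness cannot be dropped. On the unit sphere of an infinite-dimensional Hilbert
space, the cost $x\cdot y$ is minimised by semidefinite programming, although BLP has a
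gap on the triangle. A classification that includes such domains would need at least
two kinds of algorithm. Our results also do not cover discontinuous costs or hard
constraints.

The main question left open concerns precision. For Lipschitz costs on a cube, the time
needed to estimate the optimum is polynomial in $1/\eps$. We do not know whether every
tractable semialgebraic language can be solved in time polynomial in $\log(1/\eps)$. A
positive answer would give an exact dichotomy for continuous piecewise linear languages
with rational data on polytopes.

\appendix

\section{Proof of Lemma~\ref{lem:closure}}\label{app:closure}

\begin{proof}
(a) For $D^n$ take $\varphi=0$. For a product of two definable sets, add their
functions for $\eps/2$. For a projection, minimise $\varphi$ over the discarded
coordinates.

(b) By Lemma~\ref{lem:penalty}, for every $\eta>0$ there is an expressible $\varphi$
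such that $\min_y(h(x,y)+\varphi(y))$ is within $\eta$ of $\min_{y\in Y}h(x,y)$ for all
$x$.

(c) Let $Z=\argmin_Yu$, assume that $\min_Yu=0$, and fix $\eps>0$. By compactness there
is a $\gamma>0$ such that $u\ge\gamma$ at all points of $Y$ at distance at least
$\eps/2$ from $Z$. Put $\eta=\eps\gamma/2$. Choose $\beta\le\eps/2$ so that $u$ varies
by at most $\eta$ over distances below $\beta$. Take a non-negative expressible
$\varphi$ that is at most $\eta$ on $Y$ and at least $\gamma+\max|u|$ at distance
$\beta$ or more from $Y$. Put
\[
 \varphi'=(\varphi+u+\eta)/\gamma .
\]
On $Z$ we have $\varphi'\le\eps$. If $\dist(x,Y)\ge\beta$, then $\varphi'(x)\ge1$.
Otherwise $\varphi'(x)\ge u(r_Y(x))/\gamma\ge0$. In the latter case, if also
$\dist(x,Z)\ge\eps$, then $r_Y(x)$ is at distance at least $\eps/2$ from $Z$, so
$\varphi'(x)\ge1$. Hence $Z$ is definable.

(d) The intersection $Y$ is closed, and it is non-empty by compactness. Also by
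compactness, some member $Y'$ of the chain lies in the open $\eps/2$-neighbourhood of
$Y$. A function that witnesses the definability of $Y'$ for $\eps/2$ witnesses that of
$Y$ for $\eps$.
\end{proof}

\section{Proof of Theorem~\ref{thm:farkas}}\label{app:farkas}

\begin{proof}
Fix $m$. The Radon probability measures on $\Omega_m$ form a weak$^*$ compact convex
set, and each inequality~\eqref{eq:fpol} defines a closed subset of it. It therefore
suffices to satisfy finitely many of the inequalities. Let these be given by symbols
$f_j$ and tuples $\bar a_{j,1},\dots,\bar a_{j,m}$ for $1\le j\le N$, and let $v_j$ be
their right-hand sides.

As $\omega$ varies, the vectors
\[
 \Big(\int f_j^A(g(\bar a_{j,1},\dots,\bar a_{j,m}))\,d\omega(g)-v_j\Big)_{1\le j\le N}
\]
form a compact convex set $C\subseteq\R^N$. Suppose that $C$ misses the non-positive
orthant. By separation there is a vector $w\ge0$ with $w\cdot z>0$ for all $z\in C$.
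Since $C$ is compact, $w$ can be taken rational.

Form an instance $I$ whose variables are the multisets
$\alpha_{j,i}=[\bar a_{j,1}[i],\dots,\bar a_{j,m}[i]]$, with equal multisets giving the
same variable. Its $j$th term has weight $w_j$, symbol $f_j$, and scope
$(\alpha_{j,1},\dots,\alpha_{j,ar(f_j)})$. Every assignment of $I$ extends to a
symmetric operation $g$. Taking $\omega$ to be the point mass at $g$ shows that
$\opt_A(I)>\sum_jw_jv_j$.

On the other hand, let $\mu_\alpha$ be uniform on the multiset $\alpha$, and let
$\lambda_j$ be uniform on the list $\bar a_{j,1},\dots,\bar a_{j,m}$. This is a feasible
solution of~\eqref{eq:blp} with value $\sum_jw_jv_j$. So BLP does not solve VCSP$(A)$, a
contradiction.
\end{proof}

\end{document}
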